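\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}

\def\BA{{\mathbf A}}
\def\BB{{\mathbf B}}
\def\BF{{\mathbf F}}
\def\BK{{\mathbf K}}
\def\BZ{{\mathbf Z}}
\def\Be{{\mathbf e}}
\def\Gg{{\mathfrak g}}
\def\Gm{{\mathfrak m}}
\def\CB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CH{{\mathcal H}}
\def\CL{{\mathcal L}}
\def\CO{{\mathcal O}}
\def\tM{{\widetilde M}}
\def\oE{{\overline E}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Loc}{Loc}
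\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\res}{res}

\begin{document}
\title[$D$-modules over an arbitrary base]
{$D$-modules on a quantized flag manifold\\ over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For transcendental $q$, Tanisaki showed that the $\Proj$-construction and the equivariant construction lead to the same category of $D$-modules on a quantized flag manifold, and identified it with a category of representations when the twist is dominant integral.
We extend the comparison to every commutative base ring, every value of $q$ and every twist.
In the same generality we compute the cohomology of the sheaf of differential operators, and prove that the derived global section functor is an equivalence if and only if the twist is regular.
At roots of unity this settles conjectures of Tanisaki which were known in type $A$ and, in a weak form, when the order of $q$ is a prime power.
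\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Fix a simply-connected complex simple algebraic group $G$ with Lie algebra $\Gg$.
The theorem of Beilinson and Bernstein \cite{BB} identifies $\Gg$-modules having a regular central character with twisted $D$-modules on the flag manifold of $G$.
In positive characteristic it survives as an equivalence of derived categories, by Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}.
Our subject is the corresponding theory for the quantized enveloping algebra at an arbitrary value of $q$.

\subsection{}
One can define $D$-modules on the quantized flag manifold as graded modules, taken modulo torsion, over a ring of operators on its homogeneous coordinate algebra.
This goes back to Lunts and Rosenberg \cite{LR}; we use the smaller rings introduced by Tanisaki \cite{T0}, \cite{TC}.
Alternatively, following Backelin and Kremnizer \cite{BK}, one can take $B$-equivariant $D$-modules on the quantized group.
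The main theorem of \cite{TC} (Theorem 9.1 there) says that the two categories are equivalent over the field of rational functions, both for the universal twist and for integral twists.
For a dominant integral twist they are moreover equivalent to the category of modules, with the corresponding central character, over the $\ad$-finite part $U^f$ of the quantized enveloping algebra (\cite{BK}, \cite[Section 10]{TC}).

It is remarked in \cite{TC}, without details, that the comparison also works at roots of unity.
The link with representations is harder to establish there.
Tanisaki \cite{T2} conjectured a derived equivalence for regular twists, for $q$ of odd order $\ell$ subject to some further conditions.
He reduced it to a conjectural formula for the cohomology of the sheaf of differential operators (see also \cite[(1.1), (1.2)]{T3}).
He proved this formula in type $A$ \cite{TK}, and proved a weak form of it, covering certain twists of finite order, when $\ell$ is a prime power \cite{T3}.
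Earlier assertions in this direction, under restrictions on $\ell$, are in \cite{BK2}, \cite{BK3}; for their status see \cite{T2} and \cite[1.5]{T3}.

\subsection{}
Let $\Lambda$ be the weight lattice and $W$ the Weyl group.
Set $\BA=\BZ[q^{\pm1/N_0}]$, where $N_0$ clears the denominators of the invariant form on $\Lambda$, and let $R=\bigoplus_{\lambda\in\Lambda}\BA k_{2\lambda}$ be the even Cartan part of the quantized enveloping algebra.
Let $\BK$ be \emph{any} commutative ring and let
\[
t:R\to\BK
\]
be \emph{any} ring homomorphism.
Thus $t$ specifies both the value of $q$ and the twist.
To these data we attach a category $\Mod(\DD^f_{\CB,t})$ by the $\Proj$-construction, an equivariant category $\Mod(\DD_G,B,t)$, a sheaf of differential operators $\DD^f_t$, and a central reduction $U^f_t$ of $U^f$.
We prove
\begin{gather}
\label{eq:I1}
\Mod(\DD^f_{\CB,t})\cong\Mod(\DD_G,B,t),
\\
\label{eq:I2}
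R\Gamma(\DD^f_t)\cong U^f_t
\end{gather}
with no hypothesis on $(\BK,t)$ (Theorems \ref{thm:comp} and \ref{thm:coh}).
Our main result (Theorem \ref{thm:main}) is that
\begin{equation}
\label{eq:I3}
R\Gamma:D^b(\Mod(\DD^f_{\CB,t}))\cong D^b(\Mod(\DD_G,B,t))\to D^b(\Mod(U^f_t))
\end{equation}
\emph{is an equivalence if and only if $t$ is regular}, that is, has trivial stabilizer in $W$ modulo every maximal ideal of $\BK$.
The formula \eqref{eq:I2} and this criterion also hold for the whole quantized enveloping algebra in place of $U^f$ (Theorem \ref{thm:full}).

Both parts of \cite[Theorem 9.1]{TC} are special cases of \eqref{eq:I1}.
When $\BK$ is the complex number field and $q$ is a root of unity, we obtain the conjectures recalled above in all types and for all $\ell$.
As explained in the introduction of \cite{TK}, they are what is needed to remove the assumption that $\ell$ is a prime power from the proof in \cite{T4} of Lusztig's multiplicity formula for non-restricted modules.

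\subsection{}
The equivalence \eqref{eq:I1} is obtained by combining an embedding of algebras from \cite{TC} with the Gabriel--Popescu theorem.
Most of the paper is devoted to \eqref{eq:I2} and \eqref{eq:I3}.

For \eqref{eq:I2} we quantize van der Kallen's filtration \cite{vdK} of the coordinate algebra of a Borel subgroup, and compute the module induced from each layer.
The layers are indexed with the help of Steinberg's weights \cite{St}.
For algebraic groups, the connection between these weights and the modules occurring in the filtration is due to Samokhin and van der Kallen \cite{SvdK}.
The use of crystal bases to control rank one induction at arbitrary $q$ follows Ryom-Hansen \cite{RH} and Woodcock \cite{Wo}.

For \eqref{eq:I3} we tensor with finite-dimensional modules, as in \cite{BB}.
The center, which is used there to separate the resulting line bundles, is too small in our situation.
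We replace it by a larger supply of operators, whose eigenvalues on extremal weights we determine using canonical bases and Kumar's theorem \cite{Ku}.
The same operators detect the failure of the equivalence at singular twists.

\subsection{}
Modules are left modules unless otherwise stated.
We write $\Delta(x)=\sum x_{(0)}\otimes x_{(1)}$, $\varepsilon$ and $S$ for the comultiplication, the counit and the antipode.
Objects are defined over $\BA$, and keep their names after extension of scalars when the base ring is clear.

\section{Quantum groups}
\subsection{}
Let $\alpha_i$, $\varpi_i$, $s_i$ ($i\in I$) be the simple roots, the fundamental weights and the simple reflections.
Let $\Lambda^+$ be the set of dominant weights, $\le$ the dominance order, and $\rho=\sum_i\varpi_i$.
The invariant form is normalized by $(\alpha,\alpha)=2$ for short roots.
For $\mu\in\Lambda$ we set $\mu_i=(\mu,\alpha_i^\vee)$, and denote by $|\mu|$ its length, by $W_\mu$ its stabilizer and by $\mu^+$ the dominant weight in $W\mu$.
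For $\lambda\in\Lambda^+$ set $\lambda^*=(-\lambda)^+$.

Let $\BF$ be the field of fractions of $\BA$.
Let $U_\BF$ be the quantized enveloping algebra over $\BF$, with generators $k_\lambda$ ($\lambda\in\Lambda$), $e_i$, $f_i$ ($i\in I$) and
\[
\Delta(k_\lambda)=k_\lambda\otimes k_\lambda,\quad
\Delta(e_i)=e_i\otimes1+k_i\otimes e_i,\quad
\Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i,
\]
where $k_i=k_{\alpha_i}$.
We set $\ad(x)(u)=\sum x_{(0)}uS(x_{(1)})$ and $\chi_\mu(k_\lambda)=q^{(\lambda,\mu)}$.
The algebra anti-involution $\tau$ given by
\[
\tau(k_\lambda)=k_\lambda,\qquad\tau(e_i)=f_ik_i,\qquad\tau(f_i)=k_i^{-1}e_i
\]
preserves $\Delta$.
We use it to turn the right modules over the negative Borel subalgebra, which appear in \cite{TC}, into left modules over the positive one.
Accordingly $B$ stands for the positive Borel subgroup.

\subsection{}
Let $U^{L,0}$ consist of the $h\in\bigoplus_\lambda\BF k_\lambda$ with $\chi_\mu(h)\in\BA$ for all $\mu$.
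Let $U^{L,+}$ and $U^{L,-}$ be generated over $\BA$ by the divided powers $e_i^{(n)}$ and $f_i^{(n)}$ respectively.
Together they generate the Lusztig form $U^L$.

Let $\BK$ be a commutative $\BA$-algebra.
By a \emph{$G$-module} over $\BK$ we mean an integrable $\Lambda$-graded $\BK\otimes U^L$-module.
We define \emph{$B$-modules} in the same way using $U^{L,0}U^{L,+}$, and \emph{$P_i$-modules} by adjoining the $f_i^{(n)}$ to this algebra.
We denote by $O(G)$ and $O(B)$ the quantized coordinate algebras over $\BA$; they are free over $\BA$, and their comodules are the $G$-modules and the $B$-modules.
They are bimodules by $(x\cdot\varphi\cdot y)(z)=\varphi(yzx)$.
We write $\res:O(G)\to O(B)$ for the restriction, and regard $\chi_\mu$ as an element of $O(B)$.
For $\varphi$ in $O(G)$ or $O(B)$ we define $\ev_\mu(\varphi)$ by
\[
\varphi|_{U^{L,0}}=\sum_\mu\ev_\mu(\varphi)\chi_\mu .
\]

The $B$-module of rank one with weight $\mu$ is denoted by $\BK_\mu$.
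Rescaling weight spaces gives $\BK_\mu\otimes X\cong X\otimes\BK_\mu$ for every $B$-module $X$.
If $X$ is free of finite rank, $X^*$ is its dual with the action defined through $S$.
For a $G$-module we also have the dual $X^\vee$ defined through $\tau$, and $(X\otimes X')^\vee=X^\vee\otimes X'^\vee$.

For $\lambda\in\Lambda^+$ let $V(\lambda)$ be the Weyl module and set $\nabla(\lambda)=V(\lambda)^\vee\cong V(\lambda^*)^*$.
For $\mu\in W\lambda$ let $v_\mu\in V(\lambda)$ be the canonical basis element of weight $\mu$.
The canonical map $V(\lambda)\to\nabla(\lambda)$ is bijective on these extremal weight spaces.
We need the following facts over $\BA$.
\begin{itemize}
\item[(W1)]
The $U^{L,+}$-module $V(\lambda^*)$ is generated by $v_{-\lambda}$, with defining relations $e_i^{(n)}v_{-\lambda}=0$ for $n>\lambda_i$ (\cite[Chapter 14]{Lu}).
\item[(W2)]
Tensor products of Weyl modules have Weyl filtrations (\cite[Chapter 27]{Lu}).
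If $X$ and $X'$ have finite Weyl filtrations, then $\Ext^1_G(X,X'^\vee)=0$.
(An extension of $V(\lambda)$ by $\nabla(\mu)$ splits by the universal property of $V(\lambda)$ if $\lambda\not<\mu$, and by duality otherwise.)
\item[(W3)]
For a finite order ideal $\pi\subset\Lambda^+$ let $O_\pi(G)$ be the intersection of $O(G)$ with the span of the matrix coefficients of the $\BF\otimes V(\nu)$, $\nu\in\pi$.
If $\nu$ is maximal in $\pi$, matrix coefficients give a bimodule isomorphism
$O_\pi(G)/O_{\pi\setminus\{\nu\}}(G)\cong\nabla(\nu)\otimes V(\nu)^*$
(\cite[29.3]{Lu}, \cite[Section 3]{T3}).
\end{itemize}

\subsection{}
\label{subsec:Ind}
We make $O(G)$ an algebra in the category of $G$-modules by $x\triangleright\varphi=\varphi\cdot\tau(x)$.
For a $G$-module $X$ the fundamental theorem on Hopf modules gives
\begin{equation}
\label{eq:Hopf}
(O(G)\otimes X)^G\cong X,\qquad
O(G)\otimes(O(G)\otimes X)^G\cong O(G)\otimes X,
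\end{equation}
by $\varepsilon\otimes1$ and by left multiplication respectively.
The right adjoint of the restriction from $G$ to $B$ is $\Ind X=(O(G)\otimes X)^B$, with evaluation map $\varepsilon\otimes1$.
Over any $\BK$, the groups $R^j\Ind X=H^j(B,O(G)\otimes X)$ are computed by the cobar complex
\[
C^j(X)=O(G)\otimes O(B)^{\otimes j}\otimes X
\qquad(\text{tensor products over }\BA).
\]
Similarly, $H^j(B,\bullet)$ is unchanged by restriction of scalars and commutes with filtered colimits.

Suppose that $\BK$ is a field.
Let $H_i$ be the induction from $B$ to $P_i$ followed by the restriction to $B$.
The following hold for every value of $q$ (see \cite{APW}, and \cite{An}, \cite{RH}, \cite{Wo} for arbitrary fields and parameters).
\begin{itemize}
\item[(I1)]
$R^j\Ind=0$ for $j>\dim G/B$, and $R\Ind\BK_{-\lambda}=V(\lambda)^*$ for $\lambda\in\Lambda^+$.
\item[(I2)]
The functor $RH_i$ can be computed in the Levi subalgebra of semisimple rank one.
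If $\mu_i\le0$, then $RH_i\BK_\mu$ is the dual Weyl module for this subalgebra with weights $\mu,\mu+\alpha_i,\dots,s_i\mu$, placed in degree $0$.
If $\mu_i>0$, it is concentrated in degree $1$ and its weights lie strictly between $\mu$ and $s_i\mu$.
\end{itemize}

\begin{lemma}
\label{lem:fiber}
Let $C$ be a complex of flat $\BA$-modules such that $H^j(C\otimes\kappa)=0$ for all $j\ge a$ and all residue fields $\kappa$ of prime ideals of $\BA$.
Then $H^j(C\otimes X)=0$ for all $j\ge a+2$ and all $\BA$-modules $X$.
\end{lemma}
\begin{proof}
We may assume that $X$ is finitely generated, and prove the vanishing for $j\ge a+\dim X$ by induction on $\dim X\le2$.
It suffices to treat $X=\BA/\mathfrak p$ with $\mathfrak p$ prime.
If $\kappa$ is its field of fractions, $\kappa/X$ is a union of finitely generated modules of smaller dimension.
Now use the long exact sequence for $X\subset\kappa$.
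\end{proof}

Apply this to $C^\bullet(\BA_\mu)$, and to $C^\bullet(\BA_{-\lambda})$ augmented by $V(\lambda)^*$.
Any $B$-module is a union of finite extensions of modules having a single weight.
Hence \emph{(I1) holds over every $\BK$, with $d=\dim G/B+2$ in place of $\dim G/B$}.
Also $\Ind\BK_{-\lambda}=0$ for $\lambda\notin\Lambda^+$, since a $B$-eigenvector in a $G$-module has dominant weight.

\subsection{}
Let $U\subset U^L$ be the De Concini--Procesi form \cite{DP}.
It is the Hopf algebra over $\BA$ generated by the $k_\lambda$ and the root vectors $(q_\alpha-q_\alpha^{-1})e_\alpha$, $(q_\alpha-q_\alpha^{-1})f_\alpha$, where $q_\alpha=q^{(\alpha,\alpha)/2}$.
Over a field in which all $q_\alpha^2\ne1$ it specializes to the De Concini--Kac algebra.
Its positive part $U^+$ is an iterated Ore extension of $\BA$, and is the dual lattice of $U^{L,-}$ for the Drinfeld pairing.
Let $\Gm$ be the augmentation ideal of $U^+$.
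We have the $\tau$-stable subalgebras
\[
U^e=\tau(U^+)\otimes R\otimes U^+,\qquad
U^f=\{u\in U^e\mid\dim\ad(U_\BF)(u)<\infty\}
\]
of $U$, with $\Delta(U^e)\subset U\otimes U^e$ and $\Delta(U^f)\subset U\otimes U^f$.
By \cite[7.1]{Jo} we have $k_{-2\rho}\in U^f$ and
\begin{equation}
\label{eq:Ore}
U^e=\bigcup_{n\ge0}U^fk_{2n\rho}=\bigcup_{n\ge0}k_{2n\rho}U^f,\qquad
U=\bigoplus_{\lambda\in\Lambda/2\Lambda}U^ek_\lambda.
\end{equation}

The Rosso form (\cite[6.20]{Ja}) gives an embedding $\beta:\BF\otimes U^e\to U_\BF^*$ with
\[
\beta(yk_{-2\lambda}x)(y'hx')=\langle y,x'\rangle\,\chi_\lambda(h)\,\langle y',x\rangle'
\]
for $x,x'\in U^+$, $y,y'\in\tau(U^+)$, $h\in U^{L,0}$.
Here both brackets are the Drinfeld pairing, rescaled by a unit of $\BA$ on each weight space.
We have
\begin{equation}
\label{eq:adO}
\beta(\ad(x)u)=\sum S^2(x_{(0)})\cdot\beta(u)\cdot S(x_{(1)}),
\end{equation}
and $\beta$ maps $\BF\otimes U^f$ onto $\BF\otimes O(G)$ (\cite[7.1]{Jo}).
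The formula for $\beta$ shows that $U^e$ consists of those $u\in\BF\otimes U^e$ with $\beta(u)(U^L)\subset\BA$.
Hence $U^e$ and $U^f$ are stable under $\ad(U^L)$.
The same formula shows that $\beta$ induces isomorphisms
\begin{equation}
\label{eq:Rosso}
U^f\cong O(G)_{\ad},\qquad
\tM:=U^e/U^e\Gm\cong O(B)_{\ad}
\end{equation}
of $G$-modules and of $B$-modules respectively, where the subscript refers to the action on the right side of \eqref{eq:adO}.
Under \eqref{eq:Rosso} the map $U^f\to\tM$ becomes $\res$, and right multiplication by $k_{-2\lambda}$ becomes right multiplication by $\chi_\lambda$.
Since $S^2$ is the conjugation by $k_{-2\rho}$, a bimodule $X\otimes X'^*$ with the action \eqref{eq:adO} is isomorphic, via $k_{2\rho}\otimes1$, to the tensor product of the modules $X$ and $X'^*$.

Set $\Be(\mu)=q^{-2(\rho,\mu)}k_{-2\mu}$, and let $W$ act on $R$ by $w\circ\Be(\mu)=\Be(w\mu)$.
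Let $Z\subset U^f$ consist of the elements which are central in $U_\BF$.
The Harish-Chandra map $Z\to\tM_0=R$ is injective with values in $R^W$.
It sends the quantum trace of $V(\nu)$ to $\sum_\mu\operatorname{rank}V(\nu)_\mu\,\Be(\mu)$, so it identifies $Z$ with $R^W$.
For $t:R\to\BK$ we set
\[
U^f_t=U^f\otimes_Z\BK,\qquad U_t=U\otimes_Z\BK.
\]
We call $t$ \emph{regular} if the $|W|$ homomorphisms $f\mapsto t(w\circ f)$ are distinct modulo each maximal ideal of $\BK$.

\section{$\CO$-modules over a base ring}
Let $\Mod(\CO_G,B)$ be the category of $O(G)$-modules in the category of $B$-modules over $\BK$.
For an object $M$ set
\[
M^N=\bigoplus_{\mu\in\Lambda}M^N(\mu),\qquad M^N(\mu)=\Hom_B(\BK_\mu,M).
\]
This is a graded module over the homogeneous coordinate algebra $A=O(G)^N$.
A graded $A$-module is called \emph{torsion} if each of its elements is killed by $A(\lambda)$ for all sufficiently dominant $\lambda$.
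Since $M$ is a direct summand of the $B$-module $O(G)\otimes M$, we have
\begin{equation}
\label{eq:cd}
H^j(B,M)=0\qquad(j>d).
\end{equation}

The following extends a result of \cite{BK} to any $\BK$.
\begin{proposition}
\label{prop:O}
The functor $O(G)\otimes_A(\bullet)$, from graded $\BK\otimes A$-modules to $\Mod(\CO_G,B)$, is exact, and its right adjoint $(\bullet)^N$ is fully faithful.
It kills exactly the torsion modules.
\end{proposition}
\begin{proof}
Set $\CL_\mu=O(G)\otimes\BK_\mu$, so that $M^N(\mu)=\Hom(\CL_\mu,M)$.
By \ref{subsec:Ind} we have $\Hom(\CL_\lambda,\CL_\mu)=\BK\otimes A(\lambda-\mu)$.
By (W1) each weight vector of a $B$-module lies in the image of a homomorphism from some $V(\lambda)\otimes\BK_\mu$.
By \eqref{eq:Hopf}, $O(G)\otimes V(\lambda)\otimes\BK_\mu$ is a finite sum of copies of $\CL_\mu$.
So the $\CL_\mu$ generate the Grothendieck category $\Mod(\CO_G,B)$.
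The first assertion is now the Gabriel--Popescu theorem for a family of generators \cite[Theorem 2.1]{Kuhn}: the associated $\Hom$-functor is fully faithful and has an exact left adjoint.

By exactness it suffices to prove the second assertion for the quotient of $\BK\otimes A$ by a graded left ideal $J$.
For $\lambda\in\Lambda^+$ the surjection $V(\lambda^*)\otimes\BK_\lambda\to\BK_0$ shows that $\CL_0$ is a quotient of a sum of copies of $\CL_\lambda$, that is,
\begin{equation}
\label{eq:unit}
O(G)A(\lambda)=O(G).
\end{equation}
Hence torsion modules are killed.

Conversely, assume $O(G)J=\CL_0$.
Finitely many elements of $J$ define a surjection $F_0\to\CL_0$, where $F_0$ is a finite sum of objects $\CL_\mu$.
Its kernel $M$ is finitely generated and projective over $\BK\otimes O(G)$.
Repeating, we get a resolution $F_\bullet\to\CL_0$ by such finite sums.
For sufficiently dominant $\lambda$ we have $\Ext^{>0}_B(\BK_\lambda,F_j)=0$ for $j\le d+1$ by (I1).
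By \eqref{eq:cd} and dimension shifting, $\Ext^1_B(\BK_\lambda,M)=0$.
Therefore $F_0^N(\lambda)\to\BK\otimes A(\lambda)$ is onto, and $J$ contains $\BK\otimes A(\lambda)$.
\end{proof}

\section{$\DD$-modules over a base ring}
\subsection{}
Fix $t:R\to\BK$.
Let $D^f$ be the graded $\BA$-subalgebra of $\End_\BF(\BF\otimes A)$ generated by the operators
\[
\ell_\varphi(\psi)=\varphi\psi,\quad
\partial_u(\psi)=u\cdot\psi,\quad
\sigma_h(\psi)=\psi\cdot h
\qquad(\varphi\in A,\ u\in U^f,\ h\in R).
\]
Let $\Mod_\Lambda(D^f,t)$ be the category of graded $\BK\otimes D^f$-modules on which $\sigma_{k_{2\lambda}}$ acts in degree $\mu$ by $q^{2(\lambda,\mu)}t(k_{2\lambda})$.
Its quotient by the modules which are torsion over $A$ is denoted by $\Mod(\DD^f_{\CB,t})$.
Let $\DD^f_t$ be the image of $D^f\otimes_R\BK$ in this quotient, and set $\Gamma=\Hom(\DD^f_t,\bullet)$.

\subsection{}
\label{subsec:C}
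Let $\CC_t$ be the category of $B$-modules $M$ over $\BK$ with a $\BK$-linear action of $U^e$ such that
\begin{itemize}
\item[(a)] the action map $U^e\otimes M\to M$ commutes with $U^{L,0}U^{L,+}$, which acts on $U^e$ by $\ad$;
\item[(b)] the actions of $U^+$ obtained from $U^+\subset U^e$ and from $U^+\subset U^{L,+}$ agree;
\item[(c)] $k_{2\lambda}\in U^e$ acts on $M_\mu$ by $q^{2(\lambda,\mu)}t(k_{2\lambda})$.
\end{itemize}
If $V$ is a $G$-module and $M\in\CC_t$, then $V\otimes M\in\CC_t$ via $\Delta$.
We define $\Mod(\DD_G,B,t)$ to be the category of $M\in\CC_t$ with an $O(G)$-module structure such that $O(G)\otimes M\to M$ is a morphism in $\CC_t$.
Such an $M$ is a module over the smash product $E=O(G)\otimes U^e$, in which $u\varphi=\sum(u_{(0)}\triangleright\varphi)u_{(1)}$.

For a $B$-module $X$ let $RU^+$ act on $X$ according to (b) and (c).
This action satisfies (a), since $\ad(U^{L,+})$ preserves each $k_{2\lambda}U^+$.
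Hence
\[
M_t(X)=U^e\otimes_{RU^+}X\cong\tau(U^+)\otimes X
\]
is an object of $\CC_t$ with the diagonal action of $B$.
The functors $M_t(\bullet)$ and $O(G)\otimes(\bullet)$ are exact, and are left adjoint to the forgetful functors from $\CC_t$ to $B$-modules and from $\Mod(\DD_G,B,t)$ to $\CC_t$.
So these forgetful functors preserve injective objects.

Set $M_t=M_t(\BK_0)=\tM\otimes_R\BK$.
For a $G$-module $V$ the natural map
\begin{equation}
\label{eq:tensor}
M_t(V)\to V\otimes M_t
\end{equation}
is bijective.
Indeed, for $y\in\tau(U^+)$ of weight $-\gamma$ it sends $y\otimes v$ to $k_\gamma v\otimes y$ plus terms whose second factor has weight $>-\gamma$.

\subsection{}
\begin{theorem}
\label{thm:comp}
For any $(\BK,t)$ the functor $O(G)\otimes_A(\bullet)$ induces an equivalence
\[
\Mod(\DD^f_{\CB,t})\cong\Mod(\DD_G,B,t).
\]
It sends $\DD^f_t$ to $O(G)\otimes M_t$, and identifies $R^j\Gamma$ with $H^j(B,\bullet)$.
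\end{theorem}
\begin{proof}
Set $\oE=E/E\Gm=O(G)\otimes\tM$.
Let $M$ be an object of $\Mod(\DD_G,B,t)$ and $m\in M^N(\mu)$.
By (a) and (b), $\overline a\mapsto am$ is a well-defined homomorphism $\oE\otimes\BA_\mu\to M$ of $E$-modules and of $B$-modules.
This applies also to $M=\oE$, with $\BK=R$.
Thus $\oE^N$ is a graded algebra, $\oE$ is an $(E,\oE^N)$-bimodule, and each $M^N$ is a graded $\oE^N$-module.

Set $E^f=O(G)\otimes U^f\subset E$.
For $u\in U^f$ write $\ad(x)(u)=\sum_r\varphi_r(x)u_r$ with $\varphi_r\in O(G)$, $u_r\in U^f$, and put
\[
\Psi(u)=\sum_r\varphi_r\otimes\tau(u_r).
\]
This is the $G$-invariant element of $E^f$ which corresponds to $\tau(u)$ in \eqref{eq:Hopf}.
Consequently $\Psi(U^f)$ commutes with $U^e$, and
\begin{equation}
\label{eq:Psi}
(E^f)^G=\Psi(U^f),\qquad E^f\cong O(G)\otimes\Psi(U^f).
\end{equation}
Our $\Psi$ is the map $\Psi_{RL}$ of \cite{TC}, transported by $\tau$.
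By \cite[Lemma 8.2]{TC} it is an algebra homomorphism and satisfies $\Psi(u)\varphi=\sum(u_{(0)}\cdot\varphi)\Psi(u_{(1)})$.
By \cite[Propositions 7.6, 9.2 and their proofs]{TC}, the rule
$\ell_\varphi\partial_u\sigma_h\mapsto\overline{\varphi\Psi(u)h}$
defines an injective homomorphism of graded algebras over $\BF$.
Since $\oE$ is free over $\BA$, it restricts to an embedding $D^f\subset\oE^N$.

We claim that
\begin{equation}
\label{eq:OD}
O(G)\otimes_AD^f\cong\oE.
\end{equation}
By Proposition \ref{prop:O} for $\BK=\BA$, the left side embeds in $O(G)\otimes_A\oE^N=\oE$.
Its image is the image of $O(G)\Psi(U^f)R$, and $O(G)\Psi(U^f)R=E$ by \eqref{eq:Psi} and \eqref{eq:Ore}.
This proves the claim.

By (c), the functor $(\bullet)^N$ takes $\Mod(\DD_G,B,t)$ to $\Mod_\Lambda(D^f,t)$.
Conversely, for $K\in\Mod_\Lambda(D^f,t)$ the module $\oE\otimes_{D^f}K$ inherits from $\oE\otimes K$ actions of $E$ and $B$ satisfying (a) and (b); here $K(\mu)$ is given the weight $\mu$.
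It satisfies (c) because $k_{2\lambda}\overline a=q^{2(\lambda,\nu)}\overline ak_{2\lambda}$ for $\overline a\in\oE_\nu$.
We have obtained a left adjoint of $(\bullet)^N$.
By \eqref{eq:OD} its underlying functor is $O(G)\otimes_A(\bullet)$, and the counit of the adjunction is that of Proposition \ref{prop:O}.
Hence it is exact, has a fully faithful right adjoint, and kills exactly the torsion modules.
Such a functor induces an equivalence from the quotient category (\cite[III.2]{Ga}).
The last sentence of the theorem follows from $\oE\otimes_R\BK=O(G)\otimes M_t$ and \ref{subsec:C}.
\end{proof}

From now on we identify the two categories.

\begin{remark}
In \cite{TC} all the $k_\lambda$ and $\sigma_{k_\lambda}$ are used, not only the even ones.
Once $t$ is extended to all $k_\lambda$ this makes no difference.
Their action is then prescribed by the analogue of (c), and it is well defined by \eqref{eq:Ore} and by the directness of $\sum_{\lambda\in\Lambda/2\Lambda}D^f\sigma_{k_\lambda}$ (\cite[Theorem 4.1 (i)]{TR}).
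So part (ii) of \cite[Theorem 9.1]{TC} is the case $\BK=\BF$, $t=\chi_\lambda$.
Part (i) is the case where $t$ is the inclusion of $R$ in $\BK=\bigoplus_\lambda\BF k_\lambda$.
\end{remark}

\section{Demazure modules}
\subsection{}
In this section $\BK$ is a field, and $t$ plays no role.
For $\mu\in\Lambda$ let
\[
Y(\mu)=U^{L,+}v_\mu\subset V(\mu^+)
\]
be the Demazure module.
We call a sum of Demazure modules in $V(\lambda)$ a \emph{Schubert submodule}.
Set $s_i*\mu=s_i\mu$ if $\mu_i>0$, and $s_i*\mu=\mu$ otherwise.
We use the following facts.
\begin{itemize}
\item[(D1)]
$Y(\mu)$ is spanned by a subset $\BB_\mu$ of the canonical basis, independent of $\BK$.
An $i$-string of the crystal which meets $\BB_\mu$ either lies in $\BB_\mu$ or meets it in its highest element only.
The union of the $i$-strings meeting $\BB_\mu$ is $\BB_{s_i*\mu}$, and $Y(s_i*\mu)$ is the $P_i$-module generated by $Y(\mu)$ (Kashiwara \cite{Ka}; see also \cite{RH}).
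\item[(D2)]
The intersection of two Schubert submodules of $V(\lambda)$ is a Schubert submodule.
Indeed, $\BB_{w\lambda}$ corresponds to the Lakshmibai--Seshadri paths whose initial direction is at most $w$ in the Bruhat order (\cite{Li}, \cite[Chapters 8, 9]{Ka2}).
\end{itemize}
For a Schubert submodule $Y$ let $s_i*Y$ be the $P_i$-module it generates.
This is again a Schubert submodule.

\begin{lemma}
\label{lem:H}
For Schubert submodules $Y'\subset Y$ we have
\[
RH_i((Y/Y')^*)\cong((s_i*Y)/(s_i*Y'))^*.
\]
\end{lemma}
\begin{proof}
Over the Levi subalgebra, $s_i*Y$ is a based module.
So it has a filtration compatible with the basis, whose layers are Weyl modules spanned by single $i$-strings (\cite[27.1]{Lu}).
By (D1) the image of $Y$ in a layer is the whole layer or its highest weight line.
Hence, over the Borel part of the Levi subalgebra, $((s_i*Y)/Y)^*$ is filtered by kernels of evaluation maps $H_i\BK_\xi\to\BK_\xi$ with $\xi_i\le0$.
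These kernels are killed by $RH_i$, by (I2) and the tensor identity.
Therefore $RH_i(Y^*)\cong RH_i((s_i*Y)^*)\cong(s_i*Y)^*$, compatibly with inclusions.
The assertion follows.
\end{proof}

For finite-dimensional $B$-modules $X$, $X'$, the tensor identities give
\[
R\Ind_B^{P_i}(X\otimes RH_iX')\cong R\Ind_B^{P_i}X\otimes R\Ind_B^{P_i}X'\cong R\Ind_B^{P_i}(RH_iX\otimes X').
\]
Take $X'=Y(\mu)^*$, and either induce to $G$ or take derived $P_i$-invariants.
By Lemma \ref{lem:H} we get
\begin{align}
\label{eq:adj1}
R\Ind(X\otimes Y(s_i*\mu)^*)&\cong R\Ind(RH_iX\otimes Y(\mu)^*),
\\
\label{eq:adj2}
R\Hom_B(Y(s_i*\mu),X)&\cong R\Hom_B(Y(\mu),RH_iX).
\end{align}

\begin{lemma}
\label{lem:proj}
Let $X$ be a finite-dimensional $B$-module whose weights have length at most $|\mu|$.
Then $\Ext^{>0}_B(Y(\mu),X)=0$, and evaluation at $v_\mu$ gives $\Hom_B(Y(\mu),X)\cong X_\mu$.
\end{lemma}
\begin{proof}
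We may assume $X=\BK_\nu$, in which case the statement on $\Hom$ is clear.
If $\mu$ is dominant, then $Y(\mu)=\BK_\mu$.
The terms of positive degree in the minimal injective resolution of $\BK_\nu$ have weights $<\nu$.
So $\Ext^{>0}_B(\BK_\mu,\BK_\nu)\ne0$ would imply $\nu>\mu$, and then $|\nu|>|\mu|$.

It remains to pass from $\mu$ to $s_i*\mu$, for which we use \eqref{eq:adj2}.
By (I2), either $RH_i\BK_\nu$ is a module with weights of length at most $|\mu|$, or it is a shifted module with weights of length less than $|\mu|$.
In the first case the right side of \eqref{eq:adj2} lies in degree $0$, and in the second it vanishes.
\end{proof}

\subsection{}
Let $\partial Y(\mu)$ be the sum of the $Y(\nu)$, where $\nu$ runs over the weights of $Y(\mu)$ in $W\mu\setminus\{\mu\}$.
As in \cite{vdK} we consider
\[
Q(\mu)=(Y(-\mu)/\partial Y(-\mu))^*.
\]
Its socle is $Q(\mu)_\mu\cong\BK_\mu$, and its other weights are shorter than $\mu$.

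\begin{lemma}
\label{lem:orth}
$R\Hom_B(Y(\nu),Q(\mu))$ is $\BK$ if $\nu=\mu$, and $0$ otherwise.
\end{lemma}
\begin{proof}
For $|\nu|\ge|\mu|$ this is Lemma \ref{lem:proj}.
For $|\nu|<|\mu|$ it suffices, by duality, to show $R\Hom_B(Y,\BK_\xi)=0$ for $|\xi|<|\mu|$ and every Schubert submodule $Y$ of $V((-\mu)^+)$.
For Demazure modules this is again Lemma \ref{lem:proj}.
Any other non-zero $Y$ is a sum $Y_1+Y_2$ of smaller Schubert submodules.
We conclude by induction on $\dim Y$, using (D2) and the exact sequence $0\to Y_1\cap Y_2\to Y_1\oplus Y_2\to Y\to0$.
\end{proof}

Choose a total order $\prec$ on $\Lambda$ such that $\nu\prec\mu$ whenever $|\nu|<|\mu|$, or $|\nu|=|\mu|$ and $\nu>\mu$.
Each element has finitely many predecessors, and all weights of $Y(\mu)$ and $Q(\mu)$ are $\preceq\mu$.
Let $O_{\preceq\mu}$ (resp.\ $O_{\prec\mu}$) be the largest submodule of $O(B)$, for the action $x\cdot\varphi$, whose weights are $\preceq\mu$ (resp.\ $\prec\mu$).
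These are subbimodules, and they exhaust $O(B)$.

\begin{proposition}
\label{prop:filt}
We have $O_{\preceq\mu}/O_{\prec\mu}\cong Q(\mu)\otimes Y(\mu)^*$ as bimodules.
\end{proposition}
\begin{proof}
Assume the result for all $\nu\prec\mu$, and set $X=O(B)/O_{\prec\mu}$.
The module $O(B)$ is injective, with $\Hom_B(Y(\nu),O(B))=Y(\nu)^*$.
For $\nu\prec\mu$ every homomorphism $Y(\nu)\to O(B)$ lands in $O_{\prec\mu}$.
So Lemma \ref{lem:orth} gives
\[
R\Hom_B(Y(\nu),X)=0\quad(\nu\prec\mu),\qquad
\Hom_B(Y(\mu),X)=Y(\mu)^*.
\]
By induction on $\nu$ we get $R\Hom_B(\BK_\nu,X)=0$ for $\nu\prec\mu$.
Hence the maps $Y(\mu)\to\BK_\mu\to Q(\mu)$ identify both $\Hom_B(Q(\mu),X)$ and $\Hom_B(\BK_\mu,X)$ with $Y(\mu)^*$.
Evaluation is then a homomorphism of bimodules $Q(\mu)\otimes Y(\mu)^*\to X$.
It is injective on the socle, hence injective.
By Lemma \ref{lem:orth} its cokernel receives no non-zero homomorphism from $Y(\nu)$ for $\nu\preceq\mu$.
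So the cokernel has no non-zero submodule with weights $\preceq\mu$, and the image is $O_{\preceq\mu}/O_{\prec\mu}$.
\end{proof}

\section{Cohomology of the sheaf of differential operators}
\subsection{}
\begin{theorem}
\label{thm:coh}
For any $(\BK,t)$ we have $R^j\Gamma(\DD^f_t)=0$ for $j>0$, and $u\mapsto\partial_u$ induces an algebra isomorphism $U^f_t\cong\Gamma(\DD^f_t)$.
Moreover, $U^f\otimes_ZR$ is flat over $R$.
\end{theorem}

By Theorem \ref{thm:comp} we have $R\Gamma(\DD^f_t)=R\Ind M_t$.
Let
\[
\theta:U^f\otimes_ZR\to\Ind\tM
\]
be adjoint to the $B$-homomorphism $u\otimes h\mapsto\overline{uh}$.
By the definition of $\Psi$ we have $\overline{\Psi(u)h}=\theta(\tau(u)\otimes h)$.
The involution $\tau$ fixes $Z$ pointwise, as it preserves the Harish-Chandra map.
So the map in the theorem is bijective exactly when the map $U^f_t\to\Ind M_t$ induced by $\theta$ is.
We will deduce the theorem from the following.

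\begin{proposition}
\label{prop:ind}
After extension of scalars from $\BA$ to any field, we have $R^j\Ind\tM=0$ for $j>0$, and $\theta$ is bijective.
In other words,
\[
R\Ind(O(B)_{\ad})\cong O(G)_{\ad}\otimes_{R^W}R.
\]
\end{proposition}

\subsection{}
For $w\in W$ set
\[
J(w)=\{i\in I\mid w\alpha_i<0\},\qquad\rho_w=\sum_{i\notin J(w)}\varpi_i,
\]
and let $W_{J(w)}$ be generated by the $s_i$ with $i\in J(w)$.
For $\lambda\in\Lambda^+$, the element $w$ is longest in $wW_\lambda$ if and only if $\lambda-\rho_w$ is dominant.
Hence we have a bijection
\begin{equation}
\label{eq:bij}
W\times\Lambda^+\to\Lambda,\qquad(w,\nu)\mapsto w(\nu+\rho_w).
\end{equation}

\begin{lemma}
\label{lem:wt}
If $\eta$ is a weight of $V(\nu)$, then $|\eta+\rho_w|\le|\nu+\rho_w|$, with equality exactly when $\eta\in W_{J(w)}\nu$.
If $\eta\ne\nu$, then $w(\eta+\rho_w)\prec w(\nu+\rho_w)$.
\end{lemma}
\begin{proof}
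We have $|\eta|\le|\nu|$ and $(\eta,\rho_w)\le(\nu,\rho_w)$.
Both are equalities if and only if $\eta\in W\nu$ and $\nu-\eta$ is a sum of roots $\alpha_i$ with $i\in J(w)$, that is, $\eta\in W_{J(w)}\nu$.
In this case $w\eta\ge w\nu$.
\end{proof}

In particular, the character of $V(\nu)$ multiplied by $\Be(w\rho_w)$ has leading term $\Be(w(\nu+\rho_w))$.
By \eqref{eq:bij} we recover Steinberg's theorem \cite{St} that the elements $\Be(w\rho_w)$, $w\in W$, form a basis of $R$ over $R^W$.

\begin{lemma}
\label{lem:layer}
Let $\BK$ be a field and $\mu=w(\nu+\rho_w)$ with $\nu\in\Lambda^+$.
Then
\[
R\Ind(Q(\mu)\otimes Y(\mu)^*)\cong\nabla(\nu)\otimes V(\nu)^*.
\]
\end{lemma}
\begin{proof}
Set $\lambda=\nu+\rho_w$ and $J=J(w)$, and take a reduced expression $w=s_{i_1}\cdots s_{i_r}$.
Write $w*\xi=s_{i_1}*(\cdots(s_{i_r}*\xi))$.
For $x\in W$ we have $w*(x\lambda)=(w*x)\lambda$, where $w*x$ is the Demazure product.
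Recall that $w*x\ge w$ in the Bruhat order, with equality if and only if $x\in W_J$.
Since $w$ is longest in $wW_\lambda$, a weight $\xi\in W\lambda$ satisfies $w*\xi=\mu$ if and only if $\xi\in W_J\lambda$.

Set $X=RH_{i_r}\cdots RH_{i_1}Q(\mu)$.
By Lemma \ref{lem:H} we have $X=(Y/Y')^*$ for some Schubert submodules $Y'\subset Y$ of $V(\lambda^*)$.
For $\xi\in W\lambda$, Lemma \ref{lem:proj} and \eqref{eq:adj2} give
\[
X_\xi\cong\Hom_B(Y(\xi),X)\cong\Hom_B(Y(w*\xi),Q(\mu)).
\]
By Lemma \ref{lem:orth} this is non-zero exactly when $\xi\in W_J\lambda$.
Taking $\xi=\lambda$ we find $Y=V(\lambda^*)$.
It follows that $Y'$ is generated by the $v_{-\xi}$ with $\xi\in W\lambda\setminus W_J\lambda$.

Among these generators are the vectors $v_{-s_j\lambda}=e_j^{(\lambda_j)}v_{-\lambda}$ for $j\notin J$.
Let $Y''$ be the submodule they generate.
By (W1) the quotient $V(\lambda^*)/Y''$ has the defining relations $e_i^{(n)}v_{-\lambda}=0$ for $n>\nu_i$.
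So it is isomorphic to $V(\nu^*)\otimes\BK_{-\rho_w}$.
By Lemma \ref{lem:wt} its weights of length $|\lambda|$ lie in $-W_J\lambda$.
Hence $Y''=Y'$, and $X\cong\nabla(\nu)\otimes\BK_{\rho_w}$.
Now \eqref{eq:adj1}, the tensor identity and (I1) give
\[
R\Ind(Q(\mu)\otimes Y(\mu)^*)\cong R\Ind(X\otimes\BK_{-\lambda})\cong\nabla(\nu)\otimes V(\nu)^*.
\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:gen}
For any $\xi\in W\nu$ the vector $v_\xi\otimes v_{-\xi}$ generates the $G$-module $V(\nu)\otimes V(\nu^*)$.
\end{lemma}
\begin{proof}
The tensor product of a highest weight module and a lowest weight module, in either order, is generated by the product of their generators.
Indeed, applying $U^{L,+}$ fills out the lowest weight factor, and applying $U^{L,-}$ then gives everything, by induction on the weight in the other factor.
This settles the case $\xi=\nu$.
The same remark for the Levi subalgebra attached to $i$ shows that $v_\xi\otimes v_{-\xi}$ and $v_{s_i\xi}\otimes v_{-s_i\xi}$ generate the same submodule.
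\end{proof}

\subsection{}
We prove Proposition \ref{prop:ind}.
The vanishing follows from \eqref{eq:Rosso}, Proposition \ref{prop:filt} and Lemma \ref{lem:layer}.
Using the basis $\{k_{-2w\rho_w}\}$ of $R$ over $Z$, we identify $\theta$ with the map adjoint to
\[
\bigoplus_{w\in W}O(G)_{\ad}\to O(B)_{\ad},\qquad
(\varphi_w)_w\mapsto\sum_w\res(\varphi_w)\chi_{w\rho_w}.
\]
For $\mu\in\Lambda$ set
\[
\pi(w,\mu)=\{\nu\in\Lambda^+\mid w(\nu+\rho_w)\preceq\mu\},\qquad
F_{\preceq\mu}=\bigoplus_{w\in W}O_{\pi(w,\mu)}(G),
\]
and define $F_{\prec\mu}$ similarly.
By Lemma \ref{lem:wt} the set $\pi(w,\mu)$ is an order ideal, and $\theta(F_{\preceq\mu})\subset\Ind O_{\preceq\mu}$.
Write $\mu=w(\nu+\rho_w)$ as in \eqref{eq:bij}.
By (W3) we obtain a homomorphism of $G$-modules
\[
\theta_\mu:F_{\preceq\mu}/F_{\prec\mu}\cong\nabla(\nu)\otimes V(\nu)^*\to\Ind(O_{\preceq\mu}/O_{\prec\mu}).
\]
It suffices to show that each $\theta_\mu$ is bijective.
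Both sides have the same dimension by Lemma \ref{lem:layer}, so we need only check injectivity.

The functional $\ev_\mu$ vanishes on $O_{\prec\mu}$, and $\ev_\mu(\res(\varphi)\chi_{w\rho_w})=\ev_{w\nu}(\varphi)$.
So the kernel of $\theta_\mu$ is a $G$-submodule on which $\ev_{w\nu}$ vanishes.
Under $\nabla(\nu)\otimes V(\nu)^*\cong(V(\nu)\otimes V(\nu^*))^\vee$, the functional $\ev_{w\nu}$ is a non-zero multiple of the pairing with $v_{w\nu}\otimes v_{-w\nu}$.
By Lemma \ref{lem:gen} the kernel is zero.
Proposition \ref{prop:ind} is proved.

\subsection{}
We now prove Theorem \ref{thm:coh}.
Consider the complex of $R$-modules
\begin{equation}
\label{eq:aug}
0\to U^f\otimes_ZR\xrightarrow{\theta}C^0(\tM)\to C^1(\tM)\to\cdots.
\end{equation}
Its terms are free over $\BA$.
It is exact by Proposition \ref{prop:ind} and Lemma \ref{lem:fiber}.
The terms $C^j(\tM)$ are free over $R$, and $R$ has finite global dimension.
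Each module of cocycles, including $U^f\otimes_ZR$, is a syzygy of arbitrarily high order, and hence is flat over $R$.
Therefore \eqref{eq:aug} stays exact after applying $(\bullet)\otimes_R\BK$.
Since $C^\bullet(\tM)\otimes_R\BK=C^\bullet(M_t)$, the theorem follows.

\begin{remark}
At $q=1$ the algebra $U^f$ becomes the coordinate algebra of $G$.
In this case Proposition \ref{prop:ind} is the known description of the cohomology of the structure sheaf of the Grothendieck--Springer resolution $G\times^BB$.
\end{remark}

\section{Operators separating extremal weights}
\subsection{}
\label{subsec:c}
In this section we work over $\BA$.
For $\lambda\in\Lambda^+$ set
\[
\CH_\lambda=\Hom_G(V(\lambda),\nabla(\lambda)\otimes U^f).
\]
For $\phi\in\CH_\lambda$ and a $U^f$-module $M$, define
\[
\phi_M:V(\lambda)\otimes M\to\nabla(\lambda)\otimes M,\qquad
v\otimes m\mapsto\sum_jv_j\otimes u_jm,
\]
where $\phi(v)=\sum_jv_j\otimes u_j$.
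This is natural in $M$.
The identity $yu=\sum\ad(y_{(0)})(u)y_{(1)}$ shows that $\phi_M$ is linear over whichever of $U^f$, $U^e$, $U_\BF$ acts on $M$.
For $M\in\CC_t$ it commutes with $B$ by (a), so it is a morphism in $\CC_t$.

List the weights of $V(\lambda)$ in an order of non-increasing height.
This gives filtrations of the $B$-modules $V=V(\lambda)$ and $V=\nabla(\lambda)$.
By \eqref{eq:tensor} we get filtrations of $V\otimes M_t$ with layers $M_t(V_\mu)$.
The $n$-th step is the subobject generated by the weight spaces of $V\otimes M_t$ for the first $n$ weights, since the quotient by this step has none of these weights.
Hence $\phi_{M_t}$ respects the filtrations.
For $\mu\in W\lambda$ both layers are $M_t(\BK_\mu)$, whose endomorphism ring is $\BK$.
Let
\[
c_\mu(\phi)\in R
\]
be the scalar induced on this layer in the universal case $\BK=R$.
For general $t$ the scalar is $t(c_\mu(\phi))$.

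\begin{proposition}
\label{prop:sep}
\begin{itemize}
\item[(i)] We have $c_{w\mu}(\phi)=w\circ c_\mu(\phi)$ for $w\in W$, $\mu\in W\lambda$.
\item[(ii)] The image of $c_\lambda:\CH_\lambda\to R$ is $R^{W_\lambda}$.
\end{itemize}
\end{proposition}

\subsection{}
We first prove a lemma on tensor products.
Let $\nu\in\Lambda^+$ and set
\[
X=V(\lambda)\otimes V(\nu),\qquad
\Omega=\{\xi\in W\nu\mid\xi_i\le0\text{ whenever }\lambda_i=0\}.
\]
Thus $\Omega$ is a set of representatives of $W_\lambda\backslash W\nu$.
Put $x_\xi=v_\lambda\otimes v_\xi$.
We regard elements of $\Hom_G(X,X^\vee)$ as bilinear forms on $X$.

\begin{lemma}
\label{lem:form}
The map $\Hom_G(X,X^\vee)\to\BA^\Omega$, $g\mapsto(g(x_\xi,x_\xi))_{\xi}$, is surjective.
\end{lemma}
\begin{proof}
The braiding (\cite[24.1, 32.1]{Lu}) is an isomorphism $X\cong V(\nu)\otimes V(\lambda)$ over $\BA$, which sends $x_\xi$ to a unit multiple of $v_\xi\otimes v_\lambda$.
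So we may take $X=V(\nu)\otimes V(\lambda)$ and $x_\xi=v_\xi\otimes v_\lambda$ instead.

By \cite[27.3]{Lu}, $X$ has a canonical basis whose crystal is the tensor product of the two crystals.
This basis contains $b\otimes v_\lambda$ for every canonical basis element $b$ of $V(\nu)$, because the quasi-$R$-matrix fixes this vector.
By \cite[27.1]{Lu} there are submodules $0=X_0\subset X_1\subset\cdots\subset X_n=X$, spanned by basis elements, such that $X_a/X_{a-1}$ is a direct sum of copies of a Weyl module $V(\eta_a)$, compatibly with the bases.
Here the $\eta_a$ are distinct, $\eta_a>\eta_{a'}$ implies $a<a'$, and the summands correspond to the connected components of the crystal.

Let $\xi\in\Omega$, and let $a=a(\xi)$ be such that $x_\xi\in X_a\setminus X_{a-1}$.
We claim that the image of $x_\xi$ is an extremal vector of its summand.
Since $\lambda+\xi$ is a weight of $V(\eta_a)$, we have $(\lambda+\xi)^+\le\eta_a$.
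Kumar's theorem \cite[Theorem 2.10]{Ku} says that at $q=1$, over the complex numbers, the $\Gg$-module generated by $x_\xi$ contains the irreducible module of highest weight $(\lambda+\xi)^+$.
Hence $(\lambda+\xi)^+=\eta_{a'}$ for some $a'\le a$.
This forces $a'=a$, and the claim follows.

Next we show that distinct $\xi,\xi'\in\Omega$ give distinct components.
By the tensor product rule, $\tilde e_i(b\otimes v_\lambda)$ is $\tilde e_ib\otimes v_\lambda$ if $\varepsilon_i(b)>\lambda_i$, and is $0$ otherwise.
In the first case we have
\[
b\in\BB_\xi\iff\tilde e_ib\in\BB_\xi
\]
by (D1).
Indeed, if $\lambda_i=0$ then $\BB_\xi$ is a union of $i$-strings, and if $\lambda_i>0$ then neither $b$ nor $\tilde e_ib$ is highest in its string.
If $x_\xi$ and $x_{\xi'}$ lie in one component, they can be raised to the same highest element.
Then $v_{\xi'}\in\BB_\xi$, so $\xi'\ge\xi$.
By symmetry $\xi=\xi'$.

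Now fix $\xi$ and $a=a(\xi)$.
Take the form on $X_a/X_{a-1}$ which is the canonical one on the summand containing $x_\xi$, and is zero on the others.
By two applications of (W2) it extends to a homomorphism $X/X_{a-1}\to(X/X_{a-1})^\vee$.
Let $g_\xi$ be its pull-back to $X$.
Then $g_\xi(x_\xi,x_\xi)$ is a unit, and $g_\xi(x_{\xi'},x_{\xi'})=0$ for $\xi'\ne\xi$ with $a(\xi')\le a$.
So the matrix $(g_\xi(x_{\xi'},x_{\xi'}))$ is invertible over $\BA$.
\end{proof}

\subsection{}
We prove Proposition \ref{prop:sep}.

(i)
For $\BK=\BF$ and $t=\chi_\eta$, the $U^e$-module $M_t$ is the Verma module $M(\eta)$ of $U_\BF$.
Over $\BF$ we identify $V(\lambda)$ with $\nabla(\lambda)$.
Let $\eta$ be sufficiently dominant, and set $\eta'=w(\eta+\rho)-\rho$, so that $M(\eta')\subset M(\eta)$.
The layers of $V(\lambda)\otimes M(\eta)$ belonging to distinct weights of $V(\lambda)$ have distinct central characters.
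So the layer for $\mu$ is a direct summand, on which $\phi$ acts by the scalar $\chi_\eta(c_\mu(\phi))$.
In the submodule $V(\lambda)\otimes M(\eta')$, the layer with this central character is the one for $w\mu$.
By naturality,
\[
\chi_{\eta'}(c_{w\mu}(\phi))=\chi_\eta(c_\mu(\phi))=\chi_{\eta'}(w\circ c_\mu(\phi)).
\]
As this holds for all sufficiently dominant $\eta$, we obtain (i).

(ii)
By (i) the image lies in $R^{W_\lambda}$.
Expand $\phi(v_\lambda)$ in a weight basis of $\nabla(\lambda)$, and let $u\in U^f$ be the coefficient of $v_\lambda$.
The other coefficients have positive weight, so they vanish in $\tM$.
Hence
\[
c_\lambda(\phi)=\overline u=\sum_{\xi\in\Lambda}\ev_\xi(\beta(u))k_{-2\xi}.
\]
Let $\nu\in\Lambda^+$ and $\pi=\{\nu'\in\Lambda^+\mid\nu'\le\nu\}$.
An element $g\in\Hom_G(X,X^\vee)$ corresponds by duality to a homomorphism
\[
V(\lambda)\to\nabla(\lambda)\otimes\nabla(\nu)\otimes V(\nu)^*
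\cong\nabla(\lambda)\otimes(O_\pi(G)/O_{\pi\setminus\{\nu\}}(G))_{\ad}.
\]
By (W2) and (W3) it lifts to $\nabla(\lambda)\otimes O_\pi(G)_{\ad}$, and so gives some $\phi\in\CH_\lambda$.
Then $c_\lambda(\phi)$ is a combination of the $\Be(\xi)$ with $\xi$ a weight of $V(\nu)$.
For $\xi\in W\nu$ the coefficient of $\Be(\xi)$ is $g(x_\xi,x_\xi)$ times a unit independent of $g$.
By Lemma \ref{lem:form} and $W_\lambda$-invariance, we can arrange that $c_\lambda(\phi)$ is the sum of the $\Be(\xi)$ over any given $W_\lambda$-orbit in $W\nu$, plus terms with $|\xi|<|\nu|$.
Induction on $|\nu|$ completes the proof.

\section{The derived Beilinson-Bernstein correspondence}
\subsection{}
We can now state our main result.
\begin{theorem}
\label{thm:main}
Let $\BK$ be a commutative ring and $t:R\to\BK$ a ring homomorphism.
The functor
\[
R\Gamma:D^b(\Mod(\DD^f_{\CB,t}))\cong D^b(\Mod(\DD_G,B,t))\to D^b(\Mod(U^f_t))
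\]
is an equivalence if $t$ is regular.
If $t$ is not regular, it is not fully faithful.
\end{theorem}

By \eqref{eq:cd} the functor $R\Gamma$ preserves boundedness and is also defined on complexes bounded above.
There it has the left adjoint
\[
\Loc=\DD^f_t\otimes^L_{U^f_t}(\bullet).
\]
Using free resolutions and Theorem \ref{thm:coh}, we see that the unit
\begin{equation}
\label{eq:unit2}
K\to R\Gamma(\Loc K)
\end{equation}
is an isomorphism, whatever $t$ is.
Set $\widetilde U=U^f\otimes_ZR$.
Since $\oE$ and $\widetilde U$ are flat over $R$, we have
\begin{equation}
\label{eq:Loc}
\Loc K\cong\oE\otimes^L_{\widetilde U}K.
\end{equation}

Recall that if a finite group acts on $R$, two homomorphisms from $R$ to a field which agree on the invariants are conjugate under the group.
Suppose that $t$ is regular and $\lambda\in\Lambda^+$.
Then the homomorphisms $f\mapsto t(w\circ f)$ on $R^{W_\lambda}$, for $w\in W/W_\lambda$, are distinct modulo each maximal ideal.
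By the independence of characters and Nakayama's lemma, the map
\begin{equation}
\label{eq:CRT}
\BK\otimes R^{W_\lambda}\to\BK^{W/W_\lambda},\qquad f\mapsto(t(w\circ f))_w
\end{equation}
is surjective.

\begin{lemma}
\label{lem:bounded}
If $t$ is regular, $\Loc$ preserves boundedness.
\end{lemma}
\begin{proof}
Regard $E$ as a right $U^f$-module through $\Psi$.
It is flat, since $E^f$ is free by \eqref{eq:Psi} and $E=\bigcup_nk_{2n\rho}E^f$.
Also $E$ is a free right $U^+$-module, and the two actions commute.
The algebra $U^+$ has finite global dimension, being an iterated Ore extension of $\BA$.
Tensoring $E$ with a finite projective resolution of $U^+/\Gm$, we see that $\oE$ has finite flat dimension over $U^f$.

By \eqref{eq:CRT} for $\lambda=\rho$, the map $R\otimes_Z\BK\to\BK^W$ is onto.
Both sides are free of rank $|W|$, so it is an isomorphism of algebras.
Hence any $U^f_t$-module $K$ is a direct summand of the $\widetilde U$-module
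$\widetilde U\otimes_{U^f}K=(R\otimes_Z\BK)\otimes_\BK K$.
As $\widetilde U$ is free over $U^f$, \eqref{eq:Loc} shows that $\Loc K$ is a direct summand of $\oE\otimes^L_{U^f}K$, which is bounded.
\end{proof}

\begin{lemma}
\label{lem:cons}
If $t$ is regular and $M\in D^b(\Mod(\DD_G,B,t))$ satisfies $R\Gamma(M)=0$, then $M=0$.
\end{lemma}
\begin{proof}
Let $I^\bullet$ be an injective resolution of $M$.
By \ref{subsec:C}, $F=\Hom_{\CC_t}(\bullet,I^\bullet)$ is an exact functor from $\CC_t$ to complexes, and $F(M_t(X))=R\Hom_B(X,M)$.
For $V=V(\lambda)$ or $\nabla(\lambda)$, the object $O(G)\otimes V\otimes M_t$ is a finite sum of copies of $\DD^f_t$ by \eqref{eq:Hopf}.
Hence $F(V\otimes M_t)$ is acyclic.

We show by induction on $|\mu|$ that $F(M_t(\BK_\mu))$ is acyclic.
Set $\lambda=\mu^+$.
The finite filtrations of \ref{subsec:c} give two spectral sequences, for $F(\nabla(\lambda)\otimes M_t)$ and $F(V(\lambda)\otimes M_t)$, both converging to zero.
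By induction, their first pages are concentrated in the columns $H^\bullet F(M_t(\BK_\xi))$ with $\xi\in W\lambda$.
So the canonical map $V(\lambda)\to\nabla(\lambda)$ identifies the two spectral sequences from the first page on.

By Proposition \ref{prop:sep} and \eqref{eq:CRT}, there is $\phi\in\BK\otimes\CH_\lambda$ which acts by $1$ on the layer for $\mu$ and by $0$ on the other extremal layers.
It gives an endomorphism of the spectral sequence which is the projection onto the column of $\mu$.
Since it commutes with the differentials, all differentials entering or leaving this column vanish.
Thus the column survives to the limit, and so it is zero.

We have shown $R\Hom_B(\BK_\mu,M)=0$ for all $\mu$.
Every non-zero $B$-module receives a non-zero homomorphism from some $\BK_\mu$.
Applying this to the lowest cohomology of $M$, we obtain $M=0$.
\end{proof}

Assume that $t$ is regular and $M$ is bounded.
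The cone of the counit $\Loc R\Gamma(M)\to M$ is bounded by Lemma \ref{lem:bounded}, and is killed by $R\Gamma$ since \eqref{eq:unit2} is an isomorphism.
It is zero by Lemma \ref{lem:cons}.
This proves the first half of Theorem \ref{thm:main}.

\subsection{}
\label{subsec:sing}
Assume now that $t$ is not regular, and that $R\Gamma$ is fully faithful.
Testing against shifts of injective objects, we see that the counit $\Loc R\Gamma(M)\to M$ is an isomorphism for every bounded $M$.
By \eqref{eq:Loc} and \ref{subsec:Ind}, both functors commute with restriction of scalars.
So the same holds over the residue field of any maximal ideal of $\BK$, and we may assume that $\BK$ is a field.

The algebra $R\otimes_Z\BK$ has dimension $|W|$.
Its maximal ideals come from the $W$-conjugates of $t$, so there are fewer than $|W|$ of them, and $W$ permutes them transitively.
Hence its local ring at $t$ has dimension greater than one over $\BK$.
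Therefore $t$ lifts to a surjection
\[
t':\BK\otimes R\to\BK[\epsilon]/(\epsilon^2)
\]
which agrees with $t$ on $Z$.
We get an exact sequence
\[
0\to\DD^f_t\xrightarrow{\epsilon}\DD^f_{t'}\to\DD^f_t\to0
\]
of right $U^f_t$-modules.
It yields connecting maps
\[
\delta_K:H^0(\Loc K)\to H^1(\Loc K),
\]
natural in $K\in D^b(\Mod(U^f_t))$.

Let $K$ be a complex of free modules in degrees $0$ and $1$.
Set $M=H^0(\Loc K)$ and $K'=R\Gamma(M)$.
The morphism $M\to\Loc K$ gives $K'\to K$ by \eqref{eq:unit2}.
By our assumption $\Loc K'\cong M$.
So $H^0(\Loc K')\to H^0(\Loc K)$ is bijective, while $H^1(\Loc K')=0$.
By naturality $\delta_K=0$.

We reach a contradiction by constructing such a $K$ with $\delta_K\ne0$.
By Proposition \ref{prop:sep} (ii) there is $\phi\in\BK\otimes\CH_\rho$ with $t'(c_\rho(\phi))=\epsilon$.
Trivialize $O(G)\otimes V(\rho)$ and $O(G)\otimes\nabla(\rho)$ by \eqref{eq:Hopf}.
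Then $1\otimes\phi_{U^f}$ becomes a $G$-equivariant homomorphism between free $E^f$-modules with invariant bases.
By \eqref{eq:Psi} it is the right multiplication by a matrix with entries in $\BK\otimes\Psi(U^f)$.
Let $K$ be the two-term complex of free $U^f_t$-modules given by this matrix.
By the naturality of $\phi_M$ we have, for $s=t$ and for $s=t'$,
\[
\DD^f_s\otimes_{U^f_t}K\cong O(G)\otimes\bigl[V(\rho)\otimes M_s\xrightarrow{\phi}\nabla(\rho)\otimes M_s\bigr].
\]
So $\delta_K$ is obtained by tensoring $O(G)$ with the connecting map
\[
\delta:\operatorname{Ker}\phi_{M_t}\to\operatorname{Coker}\phi_{M_t}
\]
in $\CC_t$.
The part of weight $\rho$ of the complex in brackets is $\BK\xrightarrow{0}\BK$ for $s=t$, and is the multiplication by $\epsilon$ on $\BK[\epsilon]/(\epsilon^2)$ for $s=t'$.
Hence $\delta\ne0$.
This finishes the proof of Theorem \ref{thm:main}.

\subsection{}
Finally we pass from $U^f$ to $U$.
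Define $D$, $\Mod(\DD_{\CB,t})$, $\DD_t$ and $\Gamma$ in the same way as their counterparts with the superscript $f$, using the operators $\partial_u$ for all $u\in U$.

\begin{theorem}
\label{thm:full}
For any $(\BK,t)$ we have $R\Gamma(\DD_t)\cong U_t$.
The functor
\[
R\Gamma:D^b(\Mod(\DD_{\CB,t}))\to D^b(\Mod(U_t))
\]
is an equivalence if and only if $t$ is regular.
\end{theorem}
\begin{proof}
Conjugation by $\partial_{k_\lambda}$ preserves $D^f$ and each $A(\mu)$.
By \eqref{eq:Ore} we get
\[
D=\bigoplus_{\lambda\in\Lambda/2\Lambda}\ \bigcup_{n\ge0}D^f\partial_{k_{\lambda+2n\rho}},
\]
where the directness of the sum is \cite[Theorem 4.1 (ii)]{TR}.
The same holds with the two factors interchanged.
Thus $D\cong D^f\otimes_{U^f}U$, the algebra $U$ is flat over $U^f$ on both sides, and $D\otimes_{D^f}(\bullet)$ is exact and preserves torsion modules.

So the forgetful functor $\Mod(\DD_{\CB,t})\to\Mod(\DD^f_{\CB,t})$, which is exact and faithful, has an exact left adjoint $\CE$ with $\CE(\DD^f_t)=\DD_t$.
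Hence the forgetful functor commutes with $R\Gamma$.
It takes $\DD_t\otimes^L_{U_t}K$ to $\Loc K$, since $\DD_t=\DD^f_t\otimes_{U^f_t}U_t$.
Now \eqref{eq:unit2} shows that the unit of the new adjunction is always an isomorphism; in particular $R\Gamma(\DD_t)\cong U_t$.
For regular $t$ the boundedness of the left adjoint and the invertibility of the counit follow from the case of $U^f$.

If $t$ is not regular, we repeat the argument of \ref{subsec:sing} with the complex $U_t\otimes_{U^f_t}K$.
Its connecting map is $\CE(\delta_K)$.
The image of $\delta_K$ is $M=O(G)\otimes X$ for some non-zero $X\in\CC_t$, so it remains to check that $\CE(M)\ne0$.
Put $k=k_{-2\rho}$, and suppose $\CE(M)=0$.
Then for each $m\in M^N$ there are $\lambda\in\Lambda^+$ and $n$ with $A(\lambda)\partial_k^nm=0$, whence $\partial_k^nm=0$ by \eqref{eq:unit}.
Since $M=O(G)M^N$ and $\Psi(k)\varphi=(k\cdot\varphi)\Psi(k)$, the operator $\Psi(k)$ is locally nilpotent on $M$.
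On the other hand, restriction of functions to $U^{L,0}$ maps $M$ onto $\bigoplus_\mu\chi_\mu\otimes X$.
On this quotient $\Psi(k)$ induces the invertible map $\chi_\mu\otimes x\mapsto\chi_\mu(k)\chi_\mu\otimes kx$.
This is a contradiction.
\end{proof}

\end{document}
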